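\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\ad{\operatorname{ad}}
\def\ex{\operatorname{ex}}

\begin{document}

\title[Saturation with one regular weight]{Tensor product saturation for $E_6$ and $E_7$ with one regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the saturation conjecture of Kapovich and Millson for $E_6$ and $E_7$ when one of the three weights is regular and the other two are arbitrary. As a corollary, the regular constituents of a tensor product of any two irreducible representations of these groups are determined by the generalized triangle inequalities and the root lattice condition.
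\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\g$ be a simply laced complex semisimple Lie algebra of rank $r$, with adjoint group $G$, root system $\Phi$, root lattice $Q$ and Weyl group $W$. Roots have squared length $2$, and we identify weights with coweights. We say that weights $\lambda_1,\dots,\lambda_n$ \emph{have an invariant} if
$$(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n})^{\g}\neq 0,$$
where $V_\lambda$ is the irreducible representation with extremal weight $\lambda$. They \emph{lie in the cone} if $N\lambda_1,\dots,N\lambda_n$ have an invariant for some $N>0$. Equivalently, there is a semistable tuple of flags $F\in\prod G/P_{\lambda_j}$. On dominant weights the cone is cut out by the generalized triangle inequalities, see \cite{KLM} and the survey \cite{Ku}.

For $\mathfrak{sl}_2$, three weights have an invariant exactly when they satisfy the triangle inequalities and have even sum. This is the condition $\Delta_2$ which Manon imposes at each trinode to define the semigroups of weighted trees in \cite{M}. Kapovich and Millson \cite{KM1} conjectured the same description for every simply laced $\g$: a triple which lies in the cone and has sum in $Q$ has an invariant. In type $A$ this is the theorem of Knutson and Tao \cite{KT}, which holds for any number of factors. It was proved for $D_4$ in \cite{KKM}, for $D_5$ and $D_6$ by Kiers \cite{Ki}, and for all $D_n$ in a recent preprint of OpenAI \cite{O}. For $E_6$, $E_7$ and $E_8$, the general theorem of \cite{KM2} gives an invariant after the weights are multiplied by $36$, $144$ and $3600$ respectively. We remove the first two factors as soon as one weight is regular.

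\begin{theorem}\label{main}
Let $\g$ have type $E_6$ or $E_7$, and let $\lambda,\mu,\nu$ be dominant weights with $\nu$ regular. Then $(V_\lambda\otimes V_\mu\otimes V_\nu)^{\g}\ne0$ if and only if $\lambda,\mu,\nu$ lie in the cone and $\lambda+\mu+\nu\in Q$.
\end{theorem}

\begin{corollary}
In types $E_6$ and $E_7$, a representation $V_\xi$ with $\xi$ regular occurs in $V_\lambda\otimes V_\mu$ if and only if $\lambda,\mu,-\xi$ lie in the cone and $\lambda+\mu-\xi\in Q$.
\end{corollary}

This falls short of the full conjecture. We do not treat $E_8$, or triples of three singular weights.

We divide the proof into three parts. The first gives two geometric criteria for the existence of an invariant. A \emph{polygon} with sides $\lambda_j$ is a closed chain of points in the affine Grassmannian of $G$ whose successive relative positions are the $\lambda_j$. Fix distinct points $z_1,\dots,z_n\in\C$. For $F\in\prod G/P_{\lambda_j}$, let $E(F)$ be the $G$-bundle on $\PP^1$ obtained from the trivial bundle by the Hecke modification along $F_j$ at each $z_j$. Explicitly, $F_j$ filters each representation $V$, and in an adapted basis a coordinate of weight $x$ may have a pole of order at most $x$ at $z_j$. We write $E(V)$ for the resulting vector bundle.

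\begin{theorem}\label{T1}
Let $\g$ be simply laced and $\sum\lambda_j\in Q$. The following are equivalent.
\begin{enumerate}
\item The $\lambda_j$ have an invariant.
\item There is a polygon with sides $\lambda_j$.
\item $E(F)$ is trivial for some $F$, and hence for general $F$.
\end{enumerate}
\end{theorem}
\noindent
This is proved in section \ref{sT1}. The implication $(1)\Rightarrow(2)$ is due to Kapovich, Leeb and Millson \cite{KLM}, see also \cite{H}.

The obstruction to building a polygon comes from subgroups $H\subset G$ of full rank, with root system $\Phi_H$ and root lattice $Q_H$. By the classification of Borel and de Siebenthal, those with $Q/Q_H$ nontrivial and cyclic are as follows.
$$\begin{array}{c|ccc}
[Q:Q_H]&2&3&4\\ \hline
E_6&A_1A_5&A_2A_2A_2&\\
E_7&A_7,\ A_1D_6&A_2A_5&A_1A_3A_3
\end{array}$$

\begin{definition}
Let $\lambda_1,\lambda_2,\lambda_3$ be weights, not necessarily dominant, whose sum $\sigma$ lies in $Q$ and generates $Q/Q_H$. Let $\Phi_\sigma$ be the set of roots in $\sigma+Q_H$, and let $a_j$ be the number of $\alpha\in\Phi_\sigma$ with $(\alpha,\lambda_j)>0$. The excess of the triple is
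$$\ex=a_1+a_2+a_3-|\Phi_\sigma|.$$
\end{definition}

\begin{theorem}\label{T2}
With $H$ and $\lambda_j$ as above, suppose that $\lambda_3$ is regular, that there is a stable triple of flags of $H$ with weights $\lambda_j$, and that the $\lambda_j$ have no invariant for $\g$. Then $[Q:Q_H]\le3$ and $\ex>0$.
\end{theorem}
\noindent
This is proved in section \ref{sT2}. In the absence of an invariant, a certain pencil of connections on $\PP^1$ has only rational solutions, and we show that this is almost never possible. In section \ref{smain} we use the positive excess to deform a real folded path into an integral one.

The plan of section \ref{smain} is that of the type $D$ proof in \cite{O}, which is the closest earlier work. Paths whose folds form a basis, area maximization, reordering of folds in rank two, and the use of a count to find one more fold all appear there. They build on the path models of Littelmann \cite{L} and Kapovich and Millson \cite{KM2}. Here we also have to deal with the indices $3$ and $4$, and theorem \ref{T1} replaces the constructions in \cite{O} with exterior and spin representations. In type $A$, the construction of invariants from determinants of cohomology goes back to Schofield \cite{S} and Belkale \cite{B}.

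\section{Proof of theorem \ref{T1}.}\label{sT1}

Let $\mathcal L$ be the inverse determinant of cohomology of $\ad E(-1)$, and let $\Theta$ be its canonical section. It is nonzero exactly where $E$ is trivial. We may assume that $\g$ is simple, with Coxeter number $h$.

\begin{proposition}
Condition (3) implies condition (1).
\end{proposition}

\begin{proof}
Since $\sum_\alpha(\alpha,\lambda)\alpha=2h\lambda$, the pullback of $\mathcal L$ to $\prod G/P_{\lambda_j}$ is $L^{2h}$, where $L$ is the ample line bundle given by the $\lambda_j$. Consider the stack of bundles on $\PP^1$ for the simply connected cover of $G$. There $\mathcal L$ is the $2h$-th power of the generator of the Picard group, and each positive power of the generator has a one dimensional space of sections \cite{LS}. So $\Theta$ is a $2h$-th power. Our family lifts to this stack \'etale locally, because $\sum\lambda_j\in Q$. Hence the divisor of $\Theta$ on $\prod G/P_{\lambda_j}$ is $2h$ times a $G$-stable effective divisor in $|L|$. An equation of this divisor is an invariant.
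\end{proof}

It remains to show that (2) implies (3). Let $Y$ be the product of the orbits $Gr^{\lambda_j}$ in the affine Grassmannians at the points $z_j$, and let $\overline Y$ be its closure. Let $\Omega\subset\overline Y$ be the open set where the modified bundle is trivial, and put $\partial=\Omega\setminus Y$. A point of $\Omega$ is a rational map $g:\PP^1\dashrightarrow G$ with $g(\infty)=1$ and with singularities of bounded order at the $z_j$. We refer to \cite{Z} for the standard facts on affine Grassmannians used below.

\begin{proposition}
If there is a polygon with sides $\lambda_j$, then $H^*(\Omega,\partial;\mathbb Q)\ne0$.
\end{proposition}

\begin{proof}
Consider the family over $\epsilon\in\C$ of successive modifications of types at most $\lambda_j$ at the points $\epsilon z_j$. Together with its boundary, it is locally a product over $\C$. Let $\Omega_{tot}$ be the open set where the last bundle is trivial, with fibers $\Omega_\epsilon$. Scaling $z$ gives an action of $\C^*$ which identifies the part over $\epsilon\neq0$ with $\Omega\times\C^*$.

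The space $\Omega_{tot}$ is proper over the affine scheme of pairs $(\epsilon,g)$, and the action contracts this scheme to the point $(0,1)$. The fiber over this point, with its boundary removed, is the variety $Z$ of polygons with a fixed first vertex. Therefore
$$H^*(\Omega_{tot},\partial)\cong H^*_c(Z)\cong H^*(\Omega_0,\partial).$$
If $H^*(\Omega,\partial)=0$, the Gysin sequence of $\Omega_0\subset\Omega_{tot}$ gives $H^{i-2}_c(Z)\cong H^i_c(Z)$ for all $i$. Then $H_c^*(Z)=0$, so $Z$ is empty.
\end{proof}

\begin{proposition}
If $H^*(\Omega,\partial;\mathbb Q)\neq0$, then condition (3) holds.
\end{proposition}

\begin{proof}
The group $K=\prod G[[z-z_j]]$ acts on $\overline Y$ and $\mathcal L$ through a finite dimensional quotient. Let $K_1$ be the kernel of $K\to G^n$. Let $p_1,\dots,p_M$ be a basis of the $G^n$-module generated by an extremal weight section of $\mathcal L$. The $p_i$ are $K_1$-invariant, and their common zero set is $\overline Y\setminus Y$. For $u\in\g[[z-z_j]]$ we have the usual formula for the derivative of a tau function,
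$$\frac{u\Theta}{\Theta}(g)=\pm\operatorname{Res}_{z_j}\langle u,dg\,g^{-1}\rangle,$$
where $\langle\ ,\ \rangle$ is the Killing form. The right side is the central term that appears when $u$ is conjugated by $g$ in the affine Lie algebra.

Suppose that $f=\sum|p_i/\Theta|^2$ has a critical point $g\in\Omega\setminus\partial$. Differentiating along $K_1$ shows that $dg\,g^{-1}$ has only simple poles. This means that the point $g^{-1}G[[z-z_j]]$ is fixed by loop rotation at $z_j$, so it is the modification along a flag, of type $-\lambda_j$. These modifications produce the trivial bundle. Applying the Chevalley involution gives (3).

Now suppose that $f$ has no such critical point. Choose a smooth metric on $\mathcal L$, and write $f=\varphi/\psi$ with $\varphi=\sum\|p_i\|^2$ and $\psi=\|\Theta\|^2$. We claim that for small $\delta>0$ no point of $Y$ with $\psi=\delta$ satisfies $d\log f=c\,d\log\psi$ with $c\geq0$. The derivatives of $\log\varphi$ along a basis of the Lie algebra of $K$ are bounded, because the span of the $p_i$ is $K$-stable. At such a point $(1+c)\,d\log\psi=d\log\varphi$, so the polar parts of $dg\,g^{-1}$ are bounded independently of $\delta$. These determine $dg\,g^{-1}$. Solving the differential equation from $g(\infty)=1$ then confines $g$ to a fixed compact subset of $\Omega$, on which $\psi$ is bounded below. This proves the claim.

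So for small $\delta$ there is a vector field on $\{\psi\ge\delta\}\setminus\partial$ which decreases $f$ and points inward along $\psi=\delta$. Its flow pushes the compact set $\{\psi\geq\delta\}$ into any of the neighborhoods $\{f\le\epsilon\}$ of $\partial$. The cohomology of $\{\psi\ge\delta\}$ relative to $\partial$ therefore vanishes. Letting $\delta\to0$ gives $H^*(\Omega,\partial)=0$, a contradiction.
\end{proof}

\section{Proof of theorem \ref{T2}.}\label{sT2}

We keep the hypotheses of the theorem. Let $U\subset\g$ be the sum of the root spaces of $\Phi_\sigma$. It is a minuscule representation of $H$. Stability implies that each $\lambda_j$ is nonzero on each simple factor of $H$.

\begin{proposition}
If $[Q:Q_H]=2$, then $\ex>0$.
\end{proposition}

\begin{proof}
Let $L_j$ be the system of roots orthogonal to $\lambda_j$. Let $u_j$ of them lie in $\Phi_\sigma$ and $n_j$ in $\Phi_H$, so that $u_3=n_3=0$. Since $\Phi_\sigma=-\Phi_\sigma$ we have $2\ex=|\Phi_\sigma|-u_1-u_2$. A stable triple has finite stabilizer, so $n_1+n_2\le|\Phi_H|-2r$. If $\ex\le0$, then
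$$(u_1-n_1)+(u_2-n_2)\ \ge\ |\Phi_\sigma|-|\Phi_H|+2r.$$
The right side is $28$ for $A_7$, $16$ for $A_1D_6$, and $20$ for $A_1A_5$.

The eigenspaces of an involution of a semisimple Lie algebra satisfy $\dim\mathfrak p-\dim\mathfrak k\le\operatorname{rank}$. This gives $u_j-n_j\le2\operatorname{rank}L_j\le12$, which rules out $A_7$.

In the other two cases let $\theta$ be a root of the factor $A_1$, so that $\Phi_\sigma=\{\alpha:(\alpha,\theta)=\pm1\}$. The projection $\varpi$ of $\theta$ to a simple factor of $L_j$ is zero or conjugate to a minuscule weight. A factor $A_{p+q-1}$ with $\varpi=\varpi_p$ contributes $p+q-(p-q)^2\le 4pq/(p+q)=4|\varpi|^2$ to $u_j-n_j$. Factors of type $D$ or $E_6$ contribute at most $0$. Since $(\theta,\lambda_j)\ne0$, the root $\theta$ is not in the span of $L_j$, so $\sum|\varpi|^2<2$. Thus $u_j-n_j<8$, which rules out both cases.
\end{proof}

In the remaining cases all factors of $H$ have type $A$, and we need some facts about a vector space $V$ with integer weighted flags. The degree of a subspace is the sum of all its induced weights.

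\begin{proposition}\label{typeA}
Suppose that for some choice of flags every subspace of $V$ has degree at most $d$. Then $h^0(E(V)(-1))\le d$ for general flags.
\end{proposition}

\begin{proof}
Degree is supermodular, so the subspaces of maximal degree are closed under sums and intersections. If the maximum is positive, add at a new point a flag with weight $-1$ on the quotient by a general hyperplane. This lowers the maximum by one. After at most $d$ steps the maximum is $0$, and we have a subsheaf $E'\subset E(V)$ of colength at most $d$.

While the total degree is negative, add a general line of weight $1$ at a new point. The maximum stays $0$. We end with a semistable tuple of total degree $0$, whose bundle $E''$ contains $E'$. By \cite{KT} and theorem \ref{T1}, $E''$ is trivial for general flags. Hence $H^0(E'(-1))=0$.
\end{proof}

\begin{proposition}\label{span}
Let $V$ carry three general flags which are stable, the third with distinct weights.
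\begin{enumerate}
\item If $\deg V=1$, then $E(V)=\OO(1)\oplus\OO^{\dim V-1}$. The fiber of $\OO(1)$ at $z_3$ lies in $E(V')$ for no proper subspace $V'$.
\item If $\dim V=6$ and $\deg V=2$, then $E(V)=S\oplus\OO^4$ with $S=\OO(1)^2$. The planes $S(z)\subset V$ do not all lie in one hyperplane, and do not all meet one plane.
\end{enumerate}
\end{proposition}

\begin{proof}
The splitting types follow from proposition \ref{typeA}, applied to $E(V)$ and to $E(V)(-1)$, and Riemann--Roch. The fiber of $E(V)$ at $z_3$ is the sum of the eigenlines of the residue of the trivial connection. The fiber of $E(V')$ is the sum of those indexed by some set $I$. The sections whose value at $z_3$ lies in it form the bundle $E'$ obtained by lowering by one the weights at $z_3$ outside $I$. The lowered weights are still weakly decreasing, so proposition \ref{typeA} applies to $E'$.

If (1) fails for a hyperplane $V'$, then $h^0(E'(-1))\ge1$, while stability shows that all degrees are now at most $0$. If (2) fails for a hyperplane, then $h^0(E'(-1))\geq2$, while all degrees are at most $1$. If (2) fails for a plane, then $h^0(E'(-1))\ge1$. But a subspace of positive degree has dimension at least $4$, so it loses at least $2$, and all degrees are now at most $0$.
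\end{proof}

Write $V_k$ for a $k$-dimensional representation of a factor of $H$. With suitable choices, $U$ is $V_3\otimes V_3'\otimes V_3''$, or $V_2\otimes V_4\otimes V_4'$, or $V_3\otimes\Lambda^2V_6$. Since $\sigma$ is in the class of the weights of $U$, we can shift the weights on $V_k$ so that proposition \ref{span} applies.

Let $F$ be a general triple of flags of $H$. It follows that, as a $G$-bundle, $E(F)$ has splitting type the highest weight of $U$, which is a root. So $H^0(\ad E(F)\otimes\Omega^1_{\PP^1})$ is spanned by a single rational $U$-valued form $e$. The form $e$ is a tensor product of vectors $v(z)\in V_k$ spanning the summands $\OO(1)$ and, for $V_6$, a vector $w(z)$ spanning $\Lambda^2S(z)$. Each curve $v(z)$ spans its space.

Call a $\g$-valued holomorphic form $\eta$ on a small disc \emph{tame} if the solution of $Y^{-1}dY=t\eta$ with $Y(z_0)=1$ grows at most polynomially as $t\to\infty$, locally uniformly in $z$.

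\begin{proposition}\label{tame}
The form $e$ is tame.
\end{proposition}

\begin{proof}
By theorem \ref{T1}, no triple of flags of $G$ gives the trivial bundle. Every small deformation of $E(F)$ is trivial or isomorphic to $E(F)$. So near $F$ the bundles have constant type, and there is a holomorphic family of forms $e_F$.

The Kodaira--Spencer class of moving $F_j$ by $X\in\g$ pairs with $e_F$ to give $\langle X,\operatorname{Res}_{z_j}e_F\rangle$. These classes vanish, so $e_F=d\Psi_F$ with $\Psi_F$ rational. Integrating term by term shows that near $z_j$ the function $\Psi_F$ is a constant $C_j(F)\in\g$ plus a regular section of $\ad E(F)$.

Let $F(s)$ be the integral curve through $F$ of the vector field which moves $F_j$ by $C_j(F)$. Solve $\partial_sY=\Psi_{F(s)}Y$ with $Y=1$ at $s=0$. By the local description of $\Psi$, the function $Y$ is an isomorphism $E(F)\to E(F(s))$. So it is rational in $z$, with poles of bounded order at the $z_j$. Moreover
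$$\partial_s(Y^{-1}dY)=\operatorname{Ad}(Y^{-1})e_{F(s)}\in\C e.$$
Thus for all small $t$ the solution of $Y^{-1}dY=te$, $Y(z_0)=1$ is rational with bounded poles. Its coefficients are the unique solution of a linear system depending polynomially on $t$. They are therefore rational in $t$.
\end{proof}

\begin{proposition}\label{wild}
Let $\g$ be graded by a rational coweight, and let $k(z)\in H$ be holomorphic. Suppose that $k^{-1}dk$ lies in degrees at least $-1$, with component $f\,dz$ in degree $-1$, and that $\operatorname{Ad}(k^{-1})\eta=u\,dz$ is $U$-valued and homogeneous of degree $d>-1$. If $f+u$ is not nilpotent, then $\eta$ is not tame.
\end{proposition}

\begin{proof}
Put $t=\tau^{1+d}$. Multiply $Y$ on the right by $k$ and by the power of $\tau$ given by the grading. We obtain $Y_1$ with $Y_1^{-1}Y_1'=\tau(f+u)+o(\tau)$, which we normalize by $Y_1(z_0)=1$. Its $n$-th derivative at $z_0$ is $\tau^n(f+u)^n+o(\tau^n)$. If $Y_1=O(\tau^N)$ on a disc, Cauchy's estimate gives $(f+u)^n=0$ for $n>N$.
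\end{proof}

We use two facts due to Kostant \cite{Ko}. A sum of root vectors for an affine simple system of $\g$ is not nilpotent. If $f_0$ is a sum of negative simple root vectors, and $X$ is homogeneous of positive height and not in $[f_0,\g]$, then $f_0+X$ is not nilpotent. The second holds because $f_0+X$ is conjugate to a point of the Kostant slice other than $f_0$.

\begin{corollary}\label{osc}
Suppose that each $V_k$ contains a curve which spans it, and that $\eta(z)\ne0$ is a highest weight vector of $U$ for the osculating flags of these curves at $z$. Then $\eta$ is not tame. In particular $H$ has type $A_2A_5$.
\end{corollary}

\begin{proof}
Use the osculating frames and the principal grading of $H$. The negative simple roots of $H$ and the highest weight of $U$ form an affine simple system. For $A_2A_2A_2$ and $A_1A_3A_3$ this applies to $e$, contradicting proposition \ref{tame}.
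\end{proof}

From now on $U=V_3\otimes\Lambda^2V_6$ and $e=v\otimes w\,dz$.

\begin{proposition}\label{shape}
There is a curve $a(z)$ spanning $V_6$ such that, for a suitable local scaling, $S=\langle a,a''\rangle$. There is a nonzero $\psi\in V_3^*$ such that $\psi(v)w\,dz=d\omega$, where $\omega$ is rational and proportional to $a\wedge a'$.
\end{proposition}

\begin{proof}
Work near a general point, and let $S\subset S'\subset S''$ be the osculating spaces of $S(z)$. By proposition \ref{span} they increase until they fill $V_6$. If $\dim S'=3$, there is $a\in S$ with $a'\in S$. Its direction is not constant, so $S=\langle a,a'\rangle$, contradicting corollary \ref{osc}. So $\dim S'=4$.

We grade the frame $v,v',v''$ by $1,0,-1$. If $\dim S''=6$, write $S=\langle a,b\rangle$ and grade both $a,a',a''$ and $b,b',b''$ by $1,0,-1$. Then $f+u$ is a sum of root vectors for an affine simple system of $E_6$, contradicting proposition \ref{wild}.

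So $\dim S''=5$. There is a unique line $\langle a\rangle\subset S$ with $a''\in S'$. Writing $S=\langle a,b\rangle$, we have
$$a''\equiv c_1b'+c_0b\pmod{a,a'}.$$
Grade the frame $a,a',b,b',b'',b'''$ by $1,0,0,-1,-2,-3$, shifted to have sum zero. Then $f+u=f_0+c_1X_{a'b'}$, where $X_{pq}$ sends $p$ to $q$. Here $f_0$ is the sum of $v\otimes a\wedge b$ and the shifts along the three chains of derivatives, which have $2$, $1$ and $3$ steps. Thus $f_0$ is a sum of negative simple root vectors of $E_7$.

For this simple system $v$, $a$ and $b$ have heights $1$, $-15/2$ and $11/2$, and each derivative lowers the height by one. So $X_{a'b'}$ has height $13$, and $X_{a'b}$ spans the unique root space of height $14$. Since $[f_0,X_{a'b}]=X_{a'b'}-X_{ab}$, the vector $X_{a'b'}$ is not in $[f_0,\g]$. Hence $c_1=0$. The plane $\langle a,a'\rangle$ meets $S$, so it is not constant and $c_0\ne0$. After rescaling $a$ we have $S=\langle a,a''\rangle$, and $a$ spans $V_6$.

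Put $\omega=a\wedge a'$. Then $e=\tilde v\otimes\omega'\,dz$ with $\tilde v$ proportional to $v$. The element $\tilde v\otimes\omega$ commutes with its derivative, because $\omega\wedge\omega=\omega\wedge\omega'=0$. Multiplying $Y$ on the right by $\exp(-t\,\tilde v\otimes\omega)$ therefore shows that $-\tilde v'\otimes\omega\,dz$ is tame. By corollary \ref{osc} the curve $\tilde v'$ does not span $V_3$. Since $\tilde v$ does, $\psi(\tilde v)=1$ for some $\psi$. Finally, $\omega$ is rational because $d\omega$ and the nonconstant line $\langle\omega\rangle$ are rational.
\end{proof}

Let $d_1,\dots,d_6$ be the degrees of the successive quotients of the osculating flag $E_1\subset\dots\subset E_6=E(V_6)$ of $a$. The trivial connection has logarithmic poles at the three points. So it maps each quotient to the next one twisted by $\OO(1)$, and the $i$-th map has $d_{i+1}-d_i+1$ zeros.

The map $S\to(E_6/S)(1)$ is a constant injection $\OO(1)^2\to\OO(1)^4$. Hence $E_4/S=\OO^2$, and $E_2/E_1\cong E_3/S$ has degree $d_1-1$. The bundle $E_3/S$ is the kernel of a nonzero map $\OO^2\to\OO(1)^2$, so $d_1$ is $1$ or $0$. Also $d_3=2-d_1$, $d_4=1-d_1$, $d_4-1\le d_5\le0$ and $d_6=-d_5$. The numbers of zeros of the five maps are therefore
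$$(0,2,0,1,1),\qquad(0,2,0,0,3),\qquad\text{or}\qquad(0,4,0,0,1).$$
We say that a point has type $(p,q,s)$ if the second, fourth and fifth maps vanish there to orders $p$, $q$ and $s$.

\begin{proposition}\label{even}
After possibly exchanging $z_1$ and $z_2$, these points have types $(1,1,0)$ and $(1,0,1)$, and there are no other zeros. The weights of $\lambda_1$ and $\lambda_2$ on $V_6$ have multiplicities $(3,3)$ and $(3,2,1)$.
\end{proposition}

\begin{proof}
At $z_j$ choose a basis adapted to $F_j$ in which the coordinates of $a$ have orders $n_1<\dots<n_6$. Let $x_k$ be the weight of the $k$-th basis vector. In $E(V_6)$ the coordinates have orders $m_k=n_k+x_k$. Vandermonde determinants in the $n_k$ are nonzero, so the five maps vanish to orders equal to the gaps between the sorted $m_k$. Up to a shift, $m$ is thus an arrangement of
$$0,\ 0,\ p,\ p,\ p+q,\ p+q+s.$$
Call $k<l$ a \emph{pair} if $x_k\le x_l$, and let $P_j$ be the number of pairs at $z_j$. A pair satisfies $l-k\le m_l-m_k$, and equality forces $x_k=x_l$.

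The position of $F_j$ relative to the osculating flag has codimension $15-P_j$. There are finitely many linear series on $\PP^1$ with prescribed ramification at prescribed points \cite{EH}. So the curve $a$ depends on at most $35+R$ parameters, where $R$ is the number of zeros away from the $z_j$. Since the flags are general,
$$P_1+P_2+P_3+R\ge10.$$

We bound the number $P$ of pairs at a point of type $(p,q,s)$. At most $m_l$ pairs end at $l$. At most $2p$ pairs join an entry $0$ to an entry $p$. At most $2q+s$ pairs lie among the four largest entries.

Suppose $q=0$. Then $P\le2p$ if $s=0$, and $P\le 2p+s+\min(p,2)$ in general. If $s=1$ and $p\ge2$, then $P\le 2p+1$. Indeed, an entry $0$ with $p+1$ partners is followed immediately by $p$ entries $p$ and then $p+1$, and the other $0$ then has at most $p-1$ partners.

Suppose $q=1$, so that $p\le2$ and $s\le1$. If $p=0$, then $P\le2+s$. If $p=1$, then $P\le\sum m_l=6+s$. If $p=2$, then $P\le8+s$. Indeed, an entry $0$ with four partners is followed immediately by $2,2,3,4$, and the other $0$ then has at most one partner.

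For the pattern $(0,2,0,0,3)$ these bounds give a total of at most $9$. For $(0,4,0,0,1)$ a total of $10$ requires $R=0$, a point of type $(1,0,1)$ with $P=4$, and $P=2p$ at the other two points. The last equality needs each $0$ to be followed by $p$ entries $p$, so $p\le2$. Then all three points have $p>0$ and a pair with $l-k=m_l-m_k$. This contradicts the regularity of $\lambda_3$.

For $(0,2,0,1,1)$ the sum of $2p+2q+s$ over all points is $7$. To reach $10$ we need a point of type $(1,1,0)$ with $P=6$ and one of type $(1,0,1)$ with $P=4$. At the first, $m=(0,1,2,0,1,2)$. At the second, $m$ is a concatenation of the blocks $(0,1,2)$, $(0,1)$ and $(1)$ in some order. In both cases $x$ is constant on each block and takes different values on different blocks. In particular neither point is $z_3$.
\end{proof}

These are the multiplicities of Simpson's even family of rigid local systems \cite{Si}. The next proposition finishes the proof of theorem \ref{T2}.

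\begin{proposition}
In the situation of proposition \ref{even}, $\ex>0$.
\end{proposition}

\begin{proof}
Normalize all weights on $V_3$ and $V_6$ to have sum zero. Index the weights of $\Lambda^2V_6$ by the edges of the complete graph $K_6$. Then $\Phi_\sigma$ consists of three \emph{rows} of $15$ edges, one row for each weight of $V_3$. On the edges $\lambda_1$ takes values $x,0,-x$ with multiplicities $3,9,3$. Let $u,u',u''$ be the weights of $\lambda_2$ on $V_6$, with multiplicities $3,2,1$, and put $T=u+u'$.

\emph{Step 1. In some row, $\lambda_3$ is positive on at least three edges and negative on at least three.} Let $c_j$ be the weight of $V_3/\ker\psi$ at $z_j$. At any point let $k$ be the order of $\psi(v)$, and let $n$ be the order of $\omega$ as a section of $E(V_3/\ker\psi)\otimes\Lambda^2E(V_6)$. We compare orders in $d\omega=\psi(v)w\,dz$, using that $S\neq E_2$ in every fiber.

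Away from the $z_j$ we get $n=k$. Then $d\omega$ has the same order as $\omega$, so $k=0$. At $z_3$ we have $k=0$ by proposition \ref{span}. At $z_1$ and $z_2$ we again get $n=k$, and $(z-z_j)\omega'$ has order $n+1$. So the leading coordinate of $\omega$, indexed by the two entries $0$ of $m$, has order zero as a function. Its weight is therefore $k$. This says that $c_1=k_1$ and $c_2+T=k_2$. The line spanned by $v$ has degree $2/3$, so $\sum c_j=2/3+k_1+k_2$. Thus $c_3=T+2/3$.

Shift the three filtrations of $\Lambda^2V_6$ by $0$, $-T$ and $c_3$. The result has integer weights, none of which is zero at $z_3$. It is semistable \cite{T} of slope $2/3$. Hence the three positive parts span, and the three nonnegative parts have zero intersection. So there are at least $15$ positive weights in all, and at least $15$ negative ones. Of either sign, $z_1$ has $3$ and $z_2$ has at most $9$. This proves step 1.

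\emph{Step 2. We have $a_1\ge15$ and $a_2\ge14$.} An \emph{assignment} is a perfect matching of $K_6$ with one edge placed in each row. There are $90$ assignments, each consists of three roots with sum zero, and each root lies in $6$ of them. So $a_j\ge15$ unless $\lambda_j$ vanishes on some assignment. In that case $a_j$ is the sum, over the three edges of the matching, of the number of edges with a larger value.

For $j=1$ the matching has values $x,0,-x$, and the sum is $15$. For $j=2$, the comparisons implied by the order of $u,u',u''$ give the following lower bounds.
$$\begin{array}{c|ccc}
&uu',\,uu',\,uu''&uu,\,uu',\,u'u''&uu,\,u'u',\,uu''\\ \hline
u>u'>u''&15&16&18\\
u>u''>u'&15&18&17\\
u''>u>u'&16&14&17\\
u'>u>u''&14&15&19\\
u'>u''>u&15&16&21\\
u''>u'>u&14&18&16
\end{array}$$

\emph{Step 3.} Suppose $\ex\le0$. Then $a_3\le16$. Order the weights of $\lambda_3$ decreasingly, and let $R_1\supset R_2\supset R_3$ be the graphs of positive edges in the three rows. They are closed under decreasing an endpoint of an edge.

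The three positive parts of $U$ span it, because $U$ is semistable of slope $0$ and $\lambda_3$ is regular. Since $\ex\le0$, their sum is direct. Let $\ell\subset V_3$ be a line of top weight for $F_1$. The positive parts for $F_1$ and $F_3$ meet $\ell\otimes\Lambda^2V_6$ in dimensions at least $12$ and $|R_3|$. So $|R_3|\le3$. By step 1 and $a_3\le16$, the graph $R_1$ is not complete, so $56\notin R_1$.

Let $\phi(\varepsilon)$ be the number of edges in the multiset $R_2+R_3$ disjoint from $\varepsilon$. Each assignment has one or two roots positive on $\lambda_3$, and $6a_3-90\le6$ assignments have two. Hence $\sum_{\varepsilon\in R_1}\phi(\varepsilon)\le6$, and $\phi\ge6$ outside $R_1$. The assignments with $56$ in the first row show that $R_2+R_3$ has at least two edges in each perfect matching of the graph $K_4$ on $1,2,3,4$.

If $34\in R_1$, then $K_4\subset R_1$. The bound on $\sum\phi$ forces $|R_2|+|R_3|=6$ and $\phi=0$ on $R_1\setminus K_4$. So $|R_1|\ge9$, and $R_1$ contains $15$ and $25$. But $R_2$ contains $13$, so $\phi(25)>0$, a contradiction.

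If $34\notin R_1$, then $\phi(34)\ge6$. The only possible edge of $R_3$ disjoint from $34$ is $12$. So $R_2$ has five edges on $1,2,5,6$, and it contains $26$. Then $|R_1|\geq|R_2|\ge9$, contradicting $a_3\le16$.
\end{proof}

\section{Proof of theorem \ref{main}.}\label{smain}

\begin{definition}
A path for $(\lambda,\mu,\nu)$ is a piecewise linear map $y:[0,1]\to Q\otimes\R$ with $y(0)\in W\lambda$, $y(1)\in-W\mu$ and velocity $v\in W\nu$, together with an ordered list of folds which accounts for all changes of velocity. A fold at time $T$ along a root $\gamma$ replaces $v$ by $s_\gamma v$, and must satisfy $(\gamma,v)<0\le(\gamma,y(T))$. Its level is $(\gamma,y(T))$. The path is integral if all its levels are integers.
\end{definition}

Several folds may occur at one time, and together they form a \emph{break}. A fold at time $0$ or $1$ can be deleted. So can a fold of level $0$, by reflecting the rest of the path. The number $\ell(t)$ of walls separating $y(t)$ from $v(t)$ never increases, and it drops at every other fold. So after deletions the number of folds is bounded.

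\begin{proposition}\label{paths}
For a simply laced root system and weights with sum in $Q$, there is an integral path if and only if the weights have an invariant. There is a path if and only if they lie in the cone.
\end{proposition}

\begin{proof}
An invariant gives a dominant Lakshmibai--Seshadri path \cite{L}, which is an integral path. The projection of an integral path to the dominant chamber is a Hecke path, so it unfolds to a triangle in the affine building \cite{KM2}. Theorem \ref{T1} then gives an invariant. For the second statement, the admissible fold times for a given list of roots form a rational polytope, so we may take them rational and scale.
\end{proof}

Suppose that $(\lambda,\mu,\nu)$ is a counterexample to theorem \ref{main}. We treat $E_6$ first, so for $E_7$ we may assume the theorem for $E_6$. There is a path, but no integral path.

Consider a path with folds along $\gamma_1,\dots,\gamma_f$, of levels $k_1,\dots,k_f$. After the $i$-th fold put $x(t)=s_{\gamma_1}\cdots s_{\gamma_i}y(t)$. Then $x$ has constant velocity $v(0)$, and it jumps by $k_i\beta_i$ at the $i$-th fold, where $\beta_i=-s_{\gamma_1}\cdots s_{\gamma_{i-1}}\gamma_i$. Hence
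\begin{equation}\label{levels}
\sum k_i\beta_i=-\sigma,\qquad\sigma=x(0)-x(1)+v(0)\in Q.
\end{equation}
The $\beta_i$ and the $\gamma_i$ generate the same lattice. Given $x(0)$ and the roots, the times and the levels are invertible affine functions of each other.

\begin{proposition}\label{vertex}
The roots of every path span $Q\otimes\R$. If there are exactly $r$ folds, the roots generate a lattice $Q_H$ of index $2$ or $3$ which does not contain $\sigma$, and the triple $x(0),-x(1),v(0)$ has positive excess.
\end{proposition}

\begin{proof}
If the roots lie in a subsystem, proposition \ref{paths} puts this triple in the cone of the subsystem. If moreover $\sigma$ lies in its root lattice and saturation is known for it, we get an integral path. Saturation is known in types $A$, $D_4$, $D_5$ and $D_6$ \cite{KT,KKM,Ki}, and by induction for a subsystem $E_6$ of $E_7$. This excludes proper Levi subsystems, so the roots span.

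It also shows, when there are $r$ folds, that $Q_H\ne Q$ and that $\sigma$ lies in no sublattice of prime index containing $Q_H$. So $\sigma$ generates $Q/Q_H$. A semistable triple of flags of $H$ must be stable. Otherwise its associated graded triple would give a path for a proper Levi subsystem of $H$, whose roots do not span. Now apply theorem \ref{T2}.
\end{proof}

We call a path with $r$ folds a \emph{vertex}, and we call $[Q:Q_H]$ its \emph{index}.

Consider two consecutive folds of positive level at one time, with velocities $v_0,v_1,v_2$. They lie in a subsystem $A_1A_1$ or $A_2$. If a root of this subsystem vanishes at the position, then up to reflecting the rest of the path they can be replaced by one fold. Otherwise $v_0$ and $v_2$ bound a Bruhat interval of length two, and there is exactly one other admissible middle velocity $v_1'$. The four velocities form a convex quadrilateral with diagonal $v_0v_2$.

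We call the passage from $v_1$ to $v_1'$ an \emph{exchange}. It changes the levels by a unimodular transformation which preserves $\sum k_i\beta_i$. Under this transformation, the two regions of admissible levels lie on opposite sides of the hyperplane where the two times agree.

\begin{proposition}\label{flex}
At a vertex, every small displacement of $y(1)$ is realized by making exchanges and slightly moving the fold times.
\end{proposition}

\begin{proof}
By proposition \ref{vertex}, no fold can be deleted and any two consecutive simultaneous folds can be exchanged. For each list obtained by exchanges, the displacements realized form a polyhedral cone of dimension $r$. Across each facet of such a cone lies another one. So the cones cover the whole space.
\end{proof}

\begin{definition}
A direction at a vertex is a root $\gamma\notin\Phi_H$ of one of the following kinds.
\begin{enumerate}
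\item[(a)] $(\gamma,y(0))>0$ and $(\gamma,v(0))>0$.
\item[(b)] $(\gamma,y(1))<0$ and $(\gamma,v(1))>0$.
\item[(c)] $(\gamma,y)$ passes from positive to negative values along the path.
\end{enumerate}
\end{definition}

For small $t>0$ a direction gives a path with $r+1$ folds. First displace $y(1)$ by $t\gamma$. In case (a) or (b), use the velocity $s_\gamma v$ on an initial or final interval of length $t/(\gamma,v)$. In case (c), reflect the rest of the path in the hyperplane $(\gamma,\cdot)=t$ when it is reached on the way down. The old folds keep positive levels. The roots of the new path generate $Q$, the new level is $\pm t$ modulo $\Z$, and the other levels satisfy
\begin{equation}\label{dir}
\sum k_i\beta_i=-\sigma+t\gamma',\qquad\gamma'\equiv\gamma\pmod{Q_H}.
\end{equation}

For any path let $C_0$ and $C_1$ be the chambers containing $y(t)$ just after $0$ and just before $1$. Let $d$ count separating walls, and put
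$$D=d(C_0,v(0))-d(C_1,v(1))-d(C_0,C_1).$$
By the triangle inequality for $d$, this expression does not decrease if we use other closed chambers containing $y(0)$ and $y(1)$.

Say that a fold along $\gamma$ \emph{splits} if $\gamma$ is a sum of two roots which are both positive on the position and negative on the incoming velocity. For a path in general position, $\ell$ drops by one at each wall crossing. It drops by one at a fold which does not split, and by more at one which does. So $D$ is at least the number of folds. Equality holds exactly when no fold splits and no wall is crossed twice. Call a vertex \emph{tight} if $D=r$.

\begin{proposition}\label{tight}
There is a tight vertex.
\end{proposition}

\begin{proof}
The roots of a path span, so paths exist for an open set of endpoints arbitrarily close to the given ones. It is enough to find a path with $r$ folds and $D=r$ for general such endpoints, and then pass to the limit.

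Fix a general dominant vector $\rho$, put $g(y)=\max_w(w\rho,y)$, and choose a path maximizing $A=\int_0^1 g(y(t))\,dt$. Delete all deletable folds. Along any path $g\circ y$ is convex. Let $L_i$ be its linear pieces. A small perturbation which translates the path between breaks changes $L_i$ by a constant $c_i$. Its area is at least $B(c)=\int\max_i(L_i+c_i)$. The function $B$ is convex, $B(0)=A$, and $B(c)+B(-c)>2A$ unless all $c_i$ are equal.

The velocity differences at the breaks are linearly independent. Otherwise we could move the breaks in two opposite ways with fixed endpoints, and one of them would increase $A$. Since the endpoints are general, there are exactly $r$ breaks and they occur at regular points.

Next, no break $v\to v'$ can be achieved by two or more folds. Otherwise let $v^{(j)}$ be all the intermediate velocities in such sequences. Suppose that a linear form $\varphi$ vanishes on $v'-v$ and is positive on every $v^{(j)}-v$. Take such a sequence with $\sum\varphi(v_i-v)$ minimal. An exchange at the first maximum of $\varphi$ lowers this sum, which is absurd. So some convex combination of the $v^{(j)}-v$ is a multiple of $v'-v$. For each $j$, spend a short time at the velocity $v^{(j)}$ and restore the endpoint by moving the breaks. The new area is strictly greater than $B(c^{(j)})$, because a new slope occurs. The same convex combination of the $c^{(j)}$ is zero, so some area exceeds $A$. Thus each break is a single fold. It does not split, since a fold which splits is a product of three folds.

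Finally, suppose that $(\gamma,y)$ becomes negative and then positive again. Apply construction (c) at each of these two crossings. Up to the action of $W$, and to first order, the average of the two perturbations is a translation by $-t\gamma/2$ between the crossings. This increases $g$ to first order, a contradiction.
\end{proof}

\begin{proposition}\label{count}
A tight vertex has a direction $\gamma\equiv\sigma\pmod{Q_H}$. If the index is $2$, we can choose it so that the paths with $r+1$ folds which it defines have $D=r+1$.
\end{proposition}

\begin{proof}
Trim the ends of the path and put it in general position, keeping $C_0$ and $C_1$. Let $M(t)$ count the $\gamma\in\Phi_\sigma$ with $(\gamma,y)>0>(\gamma,v)$. A fold along $\delta\in\Phi_H$ exchanges the velocities of $\gamma$ and $\gamma+\delta$. This changes $M$ only if $\delta=(\gamma+\delta)+(-\gamma)$ splits the fold. So $M(0)-M(1)$ is the number of directions of kind (c) in $\Phi_\sigma$. Counting directions in $\Phi_\sigma$, we also have
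$$a_1=\#(\mathrm a)+M(0),\qquad a_2=\#(\mathrm b)+|\Phi_\sigma|-a_3-M(1).$$
Hence $\#(\mathrm a)+\#(\mathrm b)+\#(\mathrm c)=\ex>0$.

Let the index be $2$, and call the roots outside $\Phi_H$ odd. Suppose that some odd root is positive on $C_0$ and negative on $C_1$, and let $\gamma$ be one of least height for $C_0$. It is not a sum of two roots with these signs, since one of them would be odd. So $d(C_0,s_\gamma C_1)=d(C_0,C_1)-1$, and $D=r+1$.

Otherwise, after reversing time if necessary, there is a direction $\gamma$ of kind (a). Take $(\gamma,v(0))$ minimal. Consider the decompositions $\gamma=\alpha+\alpha'$ into roots positive on $v(0)$. By minimality, the odd summand is not positive on $y(0)$. Let $n$ be the number of decompositions in which it vanishes on $y(0)$. Replacing $v(0)$ by $s_\gamma v(0)$ increases $d(C_0,v(0))$ by $1+n$, and moves $C_0$ across exactly these $n$ odd walls. None of them separated $C_0$ from $C_1$, so $d(C_0,C_1)$ increases by $n$. Again $D=r+1$.
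\end{proof}

We now prolong the paths given by a direction. There are finitely many lists of roots, so one list occurs for an interval of small $t>0$. Trim the ends of these paths by $\epsilon$, rescale time, and then move the endpoints to general position by a much smaller amount. This does not change $D$.

For the perturbed data, the solutions of (\ref{levels}) form a line. It meets one at a time the hyperplanes on which a fold becomes deletable or two times agree. When two times agree the position is regular, so we make an exchange and continue. We stop when a fold becomes deletable. We call the resulting family of paths an \emph{edge}. The number $D$ is constant inside an edge.

Let $\epsilon\to0$ along a sequence for which the finite graph of all such edges does not change. The roots of an edge generate $Q$, so the limiting line (\ref{levels}) has integer points. Give it an affine coordinate $\xi$ in which these are the integers. Exchanges are unimodular, so $\xi$ continues along the edge. In the limit $\xi$ takes no integer value, because there is no integral path. In particular an edge of positive limiting length has two ends.

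At an end, the deleted fold has integer limiting level, and the remaining $r$ folds form a vertex. If its index is $m$, then the deleted level has slope $\pm m$ in $\xi$, so $\xi\in\frac1m\Z$. Therefore we may assume that
\begin{equation}\label{range}
\tfrac13\le\xi\le\tfrac23
\end{equation}
along the whole limiting edge. An end has index $2$ if $\xi=\frac12$, and index $3$ if $\xi=\frac13$ or $\frac23$. By (\ref{dir}), a direction $\gamma\equiv\sigma$ at a vertex of index $m$ has an integer point at $t=1$. So for a suitable orientation, its edge starts at $\xi=1-\frac1m$ and moves upward.

\begin{proposition}\label{three}
There is a tight vertex of index $3$.
\end{proposition}

\begin{proof}
By proposition \ref{tight} we may start from a tight vertex of index $2$. Take the edge with $D=r+1$ given by proposition \ref{count}. It contains values $\xi>\frac12$, so its upper end has $\xi=\frac23$ and index $3$. We work with the perturbed data, and look for an end of index $3$ at which deleting the fold lowers $D$.

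Deleting a fold at time $0$ or $1$ lowers $D$. Deleting a fold of level $0$ along $\gamma$ replaces $C_1$ by $s_\gamma C_1$. This lowers $D$ if the new path crosses the wall of $\gamma$ an odd number of times.

Suppose that the number of crossings is even. The crossings give directions of kind (c), alternately $\gamma$ and $-\gamma$. Their edges all have the same end chambers and end velocities, so they all have $D=r+1$. We arrived from below $\xi=\frac23$, so through a direction congruent to $-\sigma$. Fix a bijection between the crossings of the two signs, and leave through the matching crossing. Its direction is congruent to $\sigma$, so its edge starts at $\xi=\frac23$ and moves upward. By (\ref{range}) it has limiting length zero. It therefore also ends at $\xi=\frac23$, at a vertex of index $3$.

Repeat this step. No edge is used twice, because we have fixed the bijections and only the first edge has positive limiting length. So we reach a vertex of index $3$ with $D=r$. Its limit is tight.
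\end{proof}

By proposition \ref{count}, the vertex of proposition \ref{three} has a direction $\gamma\equiv\sigma$. The paths which it defines, for the unperturbed weights and small $t>0$, have $\xi=\frac23+\frac t3$. This contradicts (\ref{range}), and proves theorem \ref{main}.

\section{The hypotheses}

\begin{example}
One regular weight is not enough outside the simply laced types. For $Sp(4)$, the constituents of $V_{(a,a)}\otimes V_{(a,a)}$ are the $V_{(2b,2c)}$ with $a\ge b\ge c\ge0$. So the triple $(2,2),(2,2),(3,1)$ has no invariant, while its double has one. Its sum lies in the root lattice, and $(3,1)$ is regular. See \cite{KM1} for the whole semigroup of this group.
\end{example}

Theorem \ref{T1} holds for all simply laced types and all weights. Regularity is used throughout section \ref{sT2}, and in section \ref{smain} it guarantees that exchanges exist. For $E_8$ the index of a vertex can be as large as $6$, and factors of types $D_5$ and $E_6$ occur with index greater than $2$. We have no analogue of theorem \ref{T2} in that case.

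\end{document}
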